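# The BCOV Feynman rule and the conifold gap for Calabi–Yau complete intersections in Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a Calabi–Yau threefold that is a complete intersection of base-point-free divisors in a Fano manifold $Y$, with $H^2(Y)\cong H^2(Z)$. We prove in all genera that its Gromov–Witten potentials converge and satisfy the Feynman rule of Bershadsky–Cecotti–Ooguri–Vafa, with rational ambiguities. There is no restriction on the number of Kähler parameters. When $Y$ is a product of projective spaces, we also prove the conifold gap conjecture at the conifold points of the principal discriminant.

## 1. Results

### 1.1. Previous work

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] predicted that the genus $g$ potential of a Calabi–Yau threefold is determined by lower genera up to a rational function on the mirror moduli space. Related predictions are finite generation [YY] and the conifold gap [GV, HKQ].

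The best all-genus results for compact complete intersections concern four one-parameter hypersurfaces.

- Chang–Guo–Li [CGL1, CGL2] proved convergence, finite generation and the Feynman rule for the quintic. Guo–Janda–Ruan [GJR] gave another approach.
- Lei [Le] extended this to the weighted hypersurfaces of degrees 6, 8 and 10.
- Chang–Guo–You–Zhang [CGYZ] proved the gap for these four threefolds.

Moduli spaces aimed at toric complete intersections were constructed in [CGLLZ], and [CGYZ, §2] describes the proofs in that generality as in progress. For the gap in toric geometries and for the formal quintic, see [Br, CCFZ].

### 1.2. The Feynman rule

Let $Y$ be a Fano manifold and $L_1,\dots,L_r$ globally generated line bundles with $\sum L_i=-K_Y$. Let $Z$ be the zero locus of general sections $s_i$. Assume that $Z$ is a connected threefold, that $H^1(Z)=0$, and that $H^2(Y,\mathbb C)\to H^2(Z,\mathbb C)$ is an isomorphism.

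Examples include all Calabi–Yau complete intersections in Grassmannians and all favourable ones in products of projective spaces. All but 70 of the 7890 standard configurations of the latter kind have a favourable presentation [AGGL].

Fix a nef integral basis $p_1,\dots,p_h$ of $H^2(Y)$. Put $q^d=\prod q_a^{p_a\cdot d}$, $\theta_a=q_a\partial_{q_a}$ and $|d|=-K_Y\cdot d$. Let $J_d(z)$, with $J_0=1$, be the coefficients of the small $J$-function of $Y$. Define
$$I_Z(q,z)=q^{p/z}\sum_d q^dJ_d(z)\prod_i\prod_{m=1}^{L_i\cdot d}(L_i+mz)\Big|_Z,\qquad \varpi=I_Z(q,1).$$

Give $H^{\rm ev}(Z)$ the symplectic form $\langle a,b\rangle=\int_Z((-1)^{\deg}a)\,b$, where $\deg$ is complex degree. Let $X(a)$ be the vector of coefficients of $1,p_1,\dots,p_h$ in $a$. Write $X(\varpi)=(X^0,\dots,X^h)$ and $t^a=X^a/X^0$. Let $F_g(t)=\sum_d N_{g,d}e^{t\cdot d}$ be the Gromov–Witten potential, with the usual classical terms for $g\le1$. Put
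$$\mathcal F_g(X)=(X^0)^{2-2g}F_g(t)-\delta_{g,1}\Big(\frac{\chi(Z)}{24}-1\Big)\log X^0 .$$

Let $\mathcal V$ be the $\mathbb C(q)$-span of the derivatives of $\varpi$. Put $\alpha_0=\varpi$ and $\alpha_a=\theta_a\varpi$. By §4, $\mathcal V$ is symplectic of dimension $2h+2$, and the $\alpha_I$ $(0\le I\le h)$ span a Lagrangian.

A *gauge* is a choice of $\beta^I\in\mathcal V$ with $\langle\beta^I,\alpha_J\rangle=\delta^I_J$ and $\langle\beta^I,\beta^J\rangle=0$. The *propagators* $P^{IJ}=P^{JI}$ are defined by
$$X(\beta^I)=\sum_JP^{IJ}X(\alpha_J).\tag{1}$$

A *graph sum* is a sum over connected stable graphs, weighted by $1/|\mathrm{Aut}|$, of contractions of vertex tensors with a symmetric edge tensor. Edge tensors add when graph sums are composed.

For $2g-2+n>0$, let $\mathcal F_{g;I_1\dots I_n}$ be the $n$-th differential of $\mathcal F_g$ evaluated on $X(\alpha_{I_1}),\dots,X(\alpha_{I_n})$. The *ambiguity* $f_{g;I_1\dots I_n}$ is the graph sum with these vertices and with edges $P^{IJ}$. This is the BCOV sum in homogeneous coordinates (compare [ABK]).

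**Theorem A.**

1. There is a constant $C$, independent of $g$, with $|N_{g,d}|\le C_g\,C^{|d|}$. So all $F_g$ converge on a common domain.
2. For every gauge there are a polynomial $\Delta(q)\neq0$ and a constant $c$ such that every $\Delta^{2g-2+n}f_{g;I_1\dots I_n}$ is a polynomial in $q$ of degree at most $c(2g-2+n)$.
3. Let $Y=\prod\mathbb P^{n_a}$, with hyperplane classes $p_a$ and $L_i=\sum_a\ell_{ia}p_a$. Write $\beta^a$ and $\beta^0$ as operators in the $\theta_a$, of orders at most 2 and 3, applied to $\varpi$. The ambiguities have poles only where these operators do, or where the system
$$p_a^{n_a+1}=q_a\prod_iL_i(p)^{\ell_{ia}}\qquad(1\le a\le h)\tag{2}$$
has a nonzero solution $p\in\mathbb C^h$.

Inverting the graph sum writes $\mathcal F_g$, for $g\ge2$, as a canonical polynomial of degree at most $3g-3$ in the $P^{IJ}$ over $\mathbb C[q,\Delta^{-1}]$. This is finite generation. Cutting one edge gives the holomorphic anomaly equation for that polynomial:
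$$\frac{\partial\mathcal F_g}{\partial P^{IJ}}=-\frac12\Big(\mathcal F_{g-1;IJ}+\sum_{0<g'<g}\mathcal F_{g';I}\,\mathcal F_{g-g';J}\Big).$$

### 1.3. The gap

Continue $\varpi$ analytically. Let $\delta^0,\dots,\delta^h$ span a Lagrangian in $H^{\rm ev}(Z)$. Replace $X$ in (1) by the functionals $\langle\delta^I,\cdot\rangle$, and substitute the resulting propagators into the canonical polynomial. This defines the potential $\mathcal F_g^\delta$ in the frame $\delta$, as in [HKQ]. Put $X_\delta^I=\langle\delta^I,\varpi\rangle$.

A point of a hypersurface $\mathcal D$ is a *conifold point*, with frame $\delta$, if near it:

- the $X^I_\delta$ are holomorphic, $X^0_\delta\ne0$, and the $X^a_\delta/X^0_\delta$ are local coordinates;
- $\mathcal D=\{X^1_\delta=0\}$, and $\varpi-(X^1_\delta\log X^1_\delta)\,\delta^1$ is holomorphic.

This is the genus-zero behaviour that the gap conjecture presupposes. It normalizes the singular part of the prepotential to $\frac12(X^1_\delta)^2\log X^1_\delta$.

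For $Y=\prod\mathbb P^{n_a}$, the *principal discriminant* is the closure of the set of $q$ for which (2) has a solution with all $p_a$ and all $L_i(p)$ nonzero.

**Theorem B.** Let $Y$ be a product of projective spaces and $\mathcal D$ the principal discriminant. Near any conifold point of $\mathcal D$, and for every $g\ge2$, the function
$$\mathcal F_g^\delta-\frac{B_{2g}}{2g(2g-2)}\,(X_\delta^1)^{2-2g}$$
has no pole along $\mathcal D$.

For $h=1$ the conifold condition is classical, since the hypergeometric equation has exponents $0,1,1,2$ at $\mathcal D$. Thus the gap holds for the complete intersections $(3,3)$, $(2,4)$, $(2,2,3)$ and $(2,2,2,2)$. For $h\geq 2$ we take the condition as the definition and do not verify it family by family. We do not treat other components of the discriminant, and we do not optimize $c$.

### 1.4. Method

Our localization argument resembles the way Eynard [E] cuts a graph sum into clusters of one colour. There each cluster is an integral over moduli of curves, and the gluing data are Laplace transforms of genus-zero data. Here the colours are the fixed components of an orbifold $M$ whose correlators are polynomials, and one colour is $Z$ itself. The projector onto that colour is rational, which gives Theorem A. At a conifold point, $Z$ collides with a colour of rank one, which is Eynard's theory of one branch point. Their poles cancel, which gives Theorem B.

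Several ideas are borrowed. The orbifold $M$ is a root-stack modification of the deformation to the normal cone used in [FL]. Section 3 follows Givental's localization method as in [CGT]. Lemma 5 extends [CGL2, Theorem 3]. Transferring the gap from a point theory is the strategy of [CGYZ]. Conjugation between spectral blocks is also used in [OAI].

## 2. An orbifold with polynomial correlators

Let $W\to Y$ be the fibre product of the $\mathbb P(1,2)$-bundles with coordinates $\eta_i\in\mathcal O_i(1)$ and $y_i\in\mathcal O_i(2)\otimes L_i$. Define
$$M=\{s_i\eta_i^2=v_iy_i,\ 1\le i\le r\}\subset W\times\mathbb C^r .$$
By Bertini, every $D_I=\bigcap_{i\in I}\{s_i=0\}$ is a transverse intersection. Hence $M$ is a smooth orbifold, proper over $\mathbb C^r$.

Let $(\mathbb C^*)^r$ act with weight $\lambda_i$ on $v_i$ and $-\lambda_i$ on $y_i$. Put $\xi_i=c_1(\mathcal O_i(1))$ and $E_i=2\xi_i+L_i$. The fixed locus is $F=\coprod F_I$, where $F_I$ is given by $v=0$, by $y_i=0$ for $i\in I$, and by $\eta_i=0$ for $i\notin I$. It is a $\mu_2^{r-|I|}$-gerbe over $D_I$. On it, $\xi_i=0$ for $i\in I$ and $E_i=\lambda_i$ for $i\notin I$. In particular, $Z=F_{\{1,\dots,r\}}$ has normal Chern roots $\lambda_i$ and $L_i-\lambda_i$.

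Each $E_i$ is globally generated and pulled back from the coarse space. Give a curve of base degree $d$ and $E_i$-degrees $e_i\ge0$ the Novikov weight $Q^d\gamma^e$. By adjunction, $c_1(M)=-K_Y+\sum\xi_i$, so on such a curve
$$c_1(M)=\tfrac12\big(|d|+\textstyle\sum e_i\big).\tag{3}$$
This positivity is the reason for using $\mathbb P(1,2)$ instead of $\mathbb P^1$.

Put $k_i=(e_i-L_i\cdot d)/2$ and
$$I_M(z)=\sum_{d,e}Q^d\gamma^eJ_d(z)\prod_i\left[\frac{\prod_{m\le0}(\xi_i+mz)}{\prod_{m\le k_i}(\xi_i+mz)}\prod_{m=1}^{e_i}\frac{E_i+mz}{E_i-\lambda_i+mz}\right]\mathbf 1_{k}.\tag{4}$$
In the first fraction $m\equiv k_i \bmod\mathbb Z$, and $\mathbf 1_k$ is the unit of the sector $k\bmod\mathbb Z^r$.

The mirror theorem for toric stack bundles [JTY] and quantum Lefschetz for convex line bundles [Ts, CCIT, KKP] say that $-zI_M(-z)$ lies on the equivariant Givental cone of $M$. The $(d,e)$ term of (4) has degree minus (3). Hence $I_M=1+\tau/z+O(z^{-2})$ with $\tau$ polynomial in $(Q,\gamma)$, and $I_M$ is the $J$-function at $\tau$.

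Let $\Omega^M$ be the equivariant cohomological field theory (CohFT) of $M$ shifted by $\tau$.

**Lemma 1.** The ancestor correlators of $\Omega^M_{g,n}$ are polynomials in $(Q,\gamma)$ of degree $O(2g-2+n)$.

*Proof.* The moduli spaces are proper over $\mathbb C^r$. So integrals of non-localized classes lie in $(\prod\lambda_i)^{-1}\mathbb C[\lambda]$ and have degree at least $-r$. The class $\tau$ has degree one when the Novikov variables are graded by (3). The dimension formula therefore bounds the Novikov degree by $r$ plus the degrees of the insertions plus $O(2g-2+n)$. Ancestor classes contribute at most $3g-3+n$. ∎

From now on the $\lambda_i$ are complex numbers, linearly independent over $\mathbb Q$, with $\prod(-\lambda_i^2)=1$. The state space is $H=\bigoplus H^*_{CR}(F_I)$, with pairing $\eta$. For series in $z$ we write $(m,m')=\eta(m(-z),m'(z))$. Put
$$K=\mathbb C(Q,\gamma),\qquad q^d=Q^d\prod_i(-\gamma_i/\lambda_i)^{L_i\cdot d},\qquad b_i=\gamma_i^2 .$$

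## 3. Cutting into colours

Let $\Omega^F_\sigma$ be the CohFT of $F$, twisted by the inverse Euler class of the normal bundle and shifted by $\sigma$. For dual bases $\phi_a,\phi^a$, define $S\alpha=\alpha+\sum\phi^a\langle\!\langle\phi_a,\frac{\alpha}{z-\psi}\rangle\!\rangle_0$. We write $S_M$ and $S_\sigma$ for the two theories. Each Novikov coefficient is rational in $z$ and is expanded at $z=0$.

We use the following standard facts [CG, G, Ts].

- $S$ is symplectic, and
$$\mathsf W:=\sum\phi^a\otimes\phi^b\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-w-\psi}\Big\rangle\!\!\Big\rangle_0=\frac{\eta^{-1}-(S(z)^{-1}\otimes S(w)^{-1})\eta^{-1}}{z+w}.$$
- A descendant insertion $f(\psi)$ equals the ancestor insertion $[Sf]_+(\bar\psi)$.
- A descendant background $\mathbf t(\psi)$ has the same genus-zero two-point functions as a unique primary background $\sigma$. The corresponding point of the cone lies in $zS_\sigma^{-1}H[[z]]$.

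**Proposition 2.** There are $\sigma\equiv0$ and a symplectic power series $R(z)\equiv1$, modulo $(Q,\gamma)$, with $S_M=RS_\sigma$. Moreover, $\Omega^M$ is the graph sum with

- vertices $\Omega^F_\sigma$, translated by $T=z(1-R^{-1}1)$;
- legs $R^{-1}$;
- edges $\big(\eta^{-1}-(R(z)^{-1}\otimes R(w)^{-1})\eta^{-1}\big)/(z+w)$.

*Proof.* A fixed stable map consists of *clusters*, which are maximal connected subcurves mapped into $F$, and of covers of compact one-dimensional orbit closures. Through a fixed point there is at most one such closure for each $i$, and its weight is proportional to $\lambda_i$. So every node on a cover has nonzero smoothing weight. In the localization formula [GP, Li], contributions therefore factor at such nodes, with factor $\sum\phi_a\otimes\phi^a/(-\psi-\psi')$.

Define three genus-zero series of $M$. A prime means that we keep only the fixed maps whose markings carrying $z$ or $w$ lie on covers:
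$$\mathbf t=\tau+\sum\phi^a\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi}\Big\rangle\!\!\Big\rangle',\qquad 
\mathbf l\alpha=\alpha+\sum\phi^a\Big\langle\!\!\Big\langle\alpha,\frac{\phi_a}{-z-\psi}\Big\rangle\!\!\Big\rangle',\qquad \mathbf e=\mathsf W'.$$
These are power series in $z,w$.

Covers are contracted under the map to $\overline{\mathcal M}_{g,n}$. The clusters that survive are joined by rational trees and form a stable graph. Hence $\Omega^M$ is the graph sum with vertices the descendant theory of $F$ in the background $\mathbf t$, legs $\mathbf l$ and edges $\mathbf e$.

Let $\sigma$ correspond to $\mathbf t$. For a power series $f$, the formula for $\mathsf W$ gives
$$\mathsf Kf:=f+\sum\phi^a\Big\langle\!\!\Big\langle f(\psi),\frac{\phi_a}{-z-\psi}\Big\rangle\!\!\Big\rangle^F_\sigma=S_\sigma^{-1}[S_\sigma f]_+ .$$
Sort the fixed maps in the unprimed genus-zero series according to whether the markings lie on covers or on clusters. This gives
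$$S_M^{-1}=\mathsf K\,\mathbf l,\qquad \mathsf W_M=\mathsf W_\sigma+(\mathsf K\otimes\mathsf K)\mathbf e .$$
It also shows that $-zS_M^{-1}1$ is the point of the cone of $F$ with background $\mathbf t$.

Put $R^{-1}=[S_\sigma\mathbf l]_+=S_\sigma S_M^{-1}$, and convert all descendants to ancestors at $\sigma$. The legs become $R^{-1}$. The edges become $(S_\sigma\otimes S_\sigma)(\mathsf W_M-\mathsf W_\sigma)$, which is the stated tensor. The remaining background becomes $[S_\sigma(\mathbf t-\sigma)]_+=z-zR^{-1}1$. ∎

Suppose that the vertex theory in such a formula is a direct sum over $H=H_1\oplus H_2$. Transport the summands by $R$ to the modules $\mathcal M_i=RH_i[[z]]$. Let $\Pi_i(z)$ be the projectors onto them, and put $C_i=(R(z)\otimes R(w))\eta_i^{-1}$.

Call a symmetric tensor $C(z,w)\in\mathcal M_1\hat\otimes\mathcal M_1$ *admissible* if it agrees with $C_1$ on $w=-z$. The *$C$-correlators* are the graph sums of the first vertex theory with edge $(C_1-C)/(z+w)$. For example, $(\Pi_1(z)\otimes\Pi_1(w))\eta^{-1}$ is admissible. So is $\sum m_a(z)\otimes m^a(w)$ for a basis $m_a$ with constant pairings and its dual basis $m^a$.

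**Lemma 3.** For $n\ge1$, the $C$-correlators equal the graph sums with vertices $\Omega^M$, the same legs, and edges
$$\big(\eta^{-1}-C-(\Pi_2\otimes\Pi_2)\eta^{-1}\big)/(z+w).$$
In particular, they lie in any $\mathbb C[Q,\gamma]$-algebra containing the coefficients of $\Pi_1$, of $C$ and of the legs.

*Proof.* After transport, the edge in Proposition 2 is $(C_1+C_2-\eta^{-1})/(z+w)$. The sum of the two edges is block diagonal, with first block $(C_1-C)/(z+w)$. So a connected graph with a leg in $\mathcal M_1$ has all its vertices in the first summand. ∎

## 4. The block of $Z$

Let $\mathcal M_Z$ and $\Pi$ be the module and the projector belonging to $Z$. For a linear combination $\zeta$ of the $p_a$ and $\xi_i$, let $\partial_\zeta$ multiply each Novikov monomial by its $\zeta$-degree. In the coordinates $(q,b)$ we have $\partial_{p_a}=\theta_a$ and $\partial_{\xi_i}=b_i\partial_{b_i}$. Put
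$$A_\zeta=(\zeta+\partial_\zeta\tau)\star,\qquad\nabla_\zeta=\partial_\zeta-A_\zeta/z .$$
The matrices $A_\zeta$ are polynomial by Lemma 1. The divisor equation gives $S_M^{-1}\nabla_\zeta=(\partial_\zeta-\zeta/z)S_M^{-1}$. Hence $\nabla$ commutes with $\Pi$.

### 4.1. Leading terms

Filter $H^*(Z)((z))$ by total degree, with $\deg z=1$. Let $G^k$ be the part of degree at least $k$. Transport this filtration to $\mathcal M_Z$ by $R$.

Define $\Gamma_i(x,z)=\exp\big[(1-e^{-z\partial_x})^{-1}\log(1-x/\lambda_i)\big]$, with $\partial_x^{-1}=\int_0^x$. This series is $1$ plus terms of positive degree, and
$$\Gamma_i(x,z)/\Gamma_i(x-z,z)=1-x/\lambda_i=\Gamma_i(x,z)\Gamma_i(x,-z).$$
By the second identity, $\Gamma(z)=\prod\Gamma_i(L_i,z)$ is an isometry from the Poincaré pairing of $Z$ to the twisted pairing.

On $Z$, only the terms of (4) with all $k_i\in\mathbb Z_{\ge0}$ survive. The first identity then gives
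$$q^{p/z}I_M|_Z=\Gamma(z)\,U(z)I_Z,\qquad U=\prod_i\sum_{k\ge0}\frac{b_i^k\prod_{m=1}^{2k}(z\theta_{L_i}+mz)}{k!\,z^k\lambda_i^{2k}\,\Gamma_i(z\theta_{L_i}+2kz,z)}.\tag{5}$$
Here $\theta_{L_i}$ is the combination of the $\theta_a$ corresponding to $L_i$, and $U\in1+z\,\mathbb C[b,\theta][[z]]$.

The space $\overline{\mathcal M}_{g,n}(Z,d)$ has virtual dimension $n$. The degree-zero part of its twisting class turns its Novikov weight into $q^d$. Let $\sigma_0$ and $\sigma_1$ be the components of $\sigma|_Z$ in $H^0$ and $H^2$. It follows that on $Z$ the operator $e^{-\sigma_0/z}S_\sigma$ preserves $G^\bullet$, and that its leading part is the untwisted operator at $\sigma_1$.

Now $R^{-1}1=S_\sigma I_M(-z)$ is a power series. Its $H^0(Z)$-component forces $\sigma_0=0$. Its part of degree zero then forces
$$\sigma_1=t-\log q,\qquad R^{-1}1|_Z\equiv X^0\pmod{G^1}.$$
In particular, $\sigma|_Z$ and $T|_Z$ lie in $G^1$. Counting dimensions once more gives:

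> $(\ast)$ An $n$-point correlator of the $Z$-vertex vanishes on insertions of total degree greater than $n$. In total degree $n$ it is $(X^0)^{2-2g-n}$ times the ordinary ancestor correlator of $Z$ at $t$.

On the even part $\mathcal M_Z^{\rm ev}$, define
$$\Phi=(-z)^{\deg}\,q^{-p/z}\,\Gamma(-z)^{-1}S_M^{-1}.$$
This map turns $\nabla_{p_a}$ into $\theta_a$, and $G^\bullet$ into the $z$-adic filtration. It satisfies
$$\Phi(\Pi1)=U(-z)\varpi=\varpi+O(z),\qquad(m,m')=-z^{-3}\langle\Phi m(-z),\Phi m'(z)\rangle.\tag{6}$$

By hard Lefschetz, the $p_a$ generate $H^{\rm ev}(Z)$. Reducing modulo $(Q,\gamma)$, we see that suitable vectors $(z\nabla_p)^\nu\Pi1$ with $|\nu|\le3$ form a filtered basis of $\mathcal M_Z^{\rm ev}$. Their leading terms are $(z\theta)^\nu\varpi$.

### 4.2. Rationality

Fix a polynomial $\Delta_M(Q,\gamma)$ and an integer $N>\deg\Delta_M$. Say that an element of $K$ has *height* at most $k$ if it is $\Delta_M^{-k}$ times a polynomial of degree at most $Nk$. Heights add under products, and $\partial_\zeta$ raises height by at most one. We may enlarge $\Delta_M$ and $N$ finitely many times.

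**Lemma 4.** The coefficient $\Pi^{(k)}$ of $z^k$ in $\Pi$ has entries in $K$ of height $O(k+1)$.

*Proof.* Take $\zeta=\sum\xi_i$. On the image of $\Pi^{(0)}$, the operator $A_\zeta$ is conjugate to $(\zeta+\partial_\zeta\sigma)\star_\sigma$. This raises degree, so it is nilpotent. On any other block, the eigenvalues of $A_\zeta$ reduce to $\sum_{i\notin I}\lambda_i/2\ne0$. Thus $\Pi^{(0)}$ is the projector onto the generalized kernel of a polynomial matrix, and it is rational.

The identities $[\nabla_\zeta,\Pi]=0$ and $\Pi^2=\Pi$ read
$$[A_\zeta,\Pi^{(k)}]=\partial_\zeta\Pi^{(k-1)},\qquad\Pi^{(k)}=\sum_j\Pi^{(j)}\Pi^{(k-j)}.\tag{7}$$
The first determines the off-diagonal blocks of $\Pi^{(k)}$, on which $\operatorname{ad}A_\zeta$ is invertible. The second determines the diagonal blocks. Each step uses a fixed rational linear map. By induction, the height for $k\ge1$ is at most $c'(2k-1)$ for a large constant $c'$. ∎

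By (6), each $\langle\theta^\nu\varpi,\theta^{\nu'}\varpi\rangle$ is a coefficient of a pairing of rational vectors. It is independent of $\gamma$, so it lies in $\mathbb C(q)$. It vanishes when $|\nu|+|\nu'|<3$, because the pairing is a power series.

This proves the claims about $\mathcal V$ in §1.2. It also shows that the derivatives of order at most 2 span $\alpha_0^\perp$. We use $\Phi$ to regard $\mathcal M_Z^{\rm ev}$ as a lattice, after extending scalars:
$$z^3\mathcal V[[z]]\subset\mathcal M_Z^{\rm ev}\subset\mathcal V[[z]].\tag{8}$$
For any gauge, its associated graded module $\mathrm{gr}$ has basis $\alpha_0,\ z\alpha_a,\ z^2\beta^a,\ z^3\beta^0$.

## 5. Proof of Theorem A(1) and A(2)

### 5.1. Changing the frame

A *frame* $m$ is a homogeneous basis of $\mathrm{gr}$, over some extension field, that begins with $\alpha_0$ and has constant pairings. Put $C_m=\sum m_a(z)\otimes m^a(w)$. The vectors $z^{-\deg m_a}m_a$ with $\deg m_a\ge2$ span a Lagrangian in $\mathcal V$. Let $\beta^I_m$ be its basis with $\langle\beta^I_m,\alpha_J\rangle=\delta^I_J$.

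A *graded theory* in the frame $m$ is a system of ancestor correlators on $\mathrm{gr}$, supported in total degree $n$, that satisfies the string and dilaton equations with unit $\alpha_0$. Its graph sum with edge $V=(C_m-C_{m'})/(z+w)$ is a graded theory in the frame $m'$. Indeed, this is the action of a homogeneous $R$-matrix fixing the unit [PPZ].

Let $\mathcal A_m(x)=\exp\sum\hbar^{2g-2}\langle x^{\otimes n}\rangle_g/n!$. For $x$ of degree one, let $y(x)$ be the coefficient of $z\alpha_0$ in the frame $m$, and put $\mathcal B_m(x)=(1-y(x))\mathcal A_m(x)$.

**Lemma 5.** If $\beta^I_{m'}=\beta^I_m+\sum P^{IJ}\alpha_J$, then
$$\mathcal B_{m'}=\exp\Big(\frac{\hbar^2}2\sum P^{IJ}\partial_{z\alpha_I}\partial_{z\alpha_J}\Big)\mathcal B_m .$$

*Proof.* Let $[\cdot]_+$ be the projection defined by $m$. Expanding $1/(z+w)$ in powers of $z/w$ gives
$$V=-\sum_{a,k}(-z)^km'_a(z)\otimes[w^{-k-1}m'^a(w)]_+ .$$
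The vectors $(-z)^km'_a$ and $z^{-k-1}m'^a$ are dual for the residue of the pairing. By (6), this residue on $z\mathcal V$ is $\langle\ ,\ \rangle$. Hence the part of $V$ of bidegree $(1,1)$ is $V^{11}=\sum P^{IJ}z\alpha_I\otimes w\alpha_J$.

After a constant change of basis, $m'=e^{-\rho}m$, where $\rho=\rho_1z+\rho_2z^2+\rho_3z^3$ is homogeneous and infinitesimally symplectic. Since edges add, it suffices to work to first order in $\rho$. Then
$$(z+w)V=(\rho(z)\otimes1+1\otimes\rho(w))C_m,\qquad V=V^{11}+\alpha_0\otimes v(w)+v(z)\otimes\alpha_0,$$
with $v$ of degree 2. Comparing coefficients of $z\alpha_0$ in the first factor gives
$$(v(0),x(0))=y(\rho x),\qquad[v/z]_+=-(y\otimes1)V^{11}.$$
Differentiate the string equation along $v$ and restrict to $x$ of degree one:
$$\hbar^2(1-y)\,\partial_{\alpha_0}\partial_v\mathcal A=\hbar^2\partial_{[v/z]_+}\mathcal A+(v(0),x(0))\mathcal A .$$
The variation of $y$ is $y(\rho x)$. So the variation of $\mathcal B$ is
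$$\tfrac{\hbar^2}2(1-y)V(\partial,\partial)\mathcal A-y(\rho x)\mathcal A=\tfrac{\hbar^2}2(1-y)V^{11}(\partial,\partial)\mathcal A-\hbar^2\partial_{(y\otimes1)V^{11}}\mathcal A .$$
The right side is $\frac{\hbar^2}2V^{11}(\partial,\partial)\mathcal B$. ∎

By $(\ast)$, the leading part of the $Z$-vertex is a graded theory in the frame given by a basis of $H^{\rm ev}(Z)$. The Lagrangian of this frame is $H^4\oplus H^6=\ker X$.

By the divisor and dilaton equations, the stable Taylor coefficients of $\log\mathcal B$ in the directions $-z\alpha_I$ are exactly the $\mathcal F_{g;I_1\dots I_n}$. The factor $1-y$ accounts for the $-1$ in $\chi(Z)/24-1$. By Lemma 5 and (1), the corresponding coefficients of $\log\mathcal B_m$, for the frame $m$ of a gauge, are the ambiguities.

Say that an admissible $C$ *lifts* a frame $m$ if its even part lies in $G^3$ with leading term $C_m$, and its odd part is that of $(\Pi\otimes\Pi)\eta^{-1}$. The edge defining the $C$-correlators then lies in $G^2$. Its odd part lies in $G^3$, because $H^1(Z)=0$. So $(\ast)$ implies:

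> $(\ast\ast)$ If $C$ lifts $m$, the $C$-correlators vanish in total degree greater than $n$. On even insertions of total degree $n$, they form the graded theory in the frame $m$.

### 5.2. The ambiguities

Let $m$ be the frame of a gauge. Write each $m_a$ as a polynomial in $z$ and $z\theta$ applied to $\varpi$. Let $\tilde m_a$ be the same polynomial in $z$ and $z\nabla$ applied to $\Pi1$.

The Gram matrix of the $\tilde m_a$ is $z^{\deg m_a+\deg m_b-3}\big((m_a,m_b)+O(z)\big)$. It is a power series, and its determinant at $z=0$ is a nonzero constant. Let $g^{ab}(z)$ be its inverse. Then
$$\tfrac12\sum\big(g^{ab}(z)+g^{ab}(-w)\big)\,\tilde m_a(z)\otimes\tilde m_b(w)\tag{9}$$
is the even part of a lift of $m$. By Lemma 4, its coefficients of order $k$ have height $O(k+1)$.

Apply Lemma 3. Each graph has $O(2g-2+n)$ edges and legs, and total $\psi$-degree at most $3g-3+n$. By Lemmas 1 and 4 and $(\ast\ast)$, each ambiguity with $n\ge1$ lies in $K$ and has height $O(2g-2+n)$. The dilaton equation gives the case $n=0$.

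The ambiguities depend only on $q$. Fixing a general numerical value of $\gamma$ proves A(2).

### 5.3. Convergence

The coefficients of the small $S$-operator of $Y$ satisfy a recursion
$$(z|d|-\operatorname{ad}c_1)S_d=\sum_{d'\ne0}A_{d'}S_{d-d'},$$
with finitely many $d'$ because $Y$ is Fano. At $z=1/|d|$ the operator on the left has a fixed inverse. By homogeneity, the values of $S_{d-d'}$ at $1/|d|$ and at $1/|d-d'|$ differ in norm by a bounded factor. So $\|S_d(1/|d|)\|$ grows at most exponentially. Hence $\|J_d(1)\|\le C^{|d|}/|d|!$, and $I_Z$ converges near $q=0$.

The logarithms cancel in (1). By A(2), all $F_g$ with $g\ge2$, and the stable derivatives of $F_0$ and $F_1$, are meromorphic on one polydisc, with poles in one fixed hypersurface. Shrink the polydisc so that it meets only the components of this hypersurface that pass through $0$.

Each of these functions is also a formal power series in $q$. A formal power series that is a quotient of convergent ones converges. So none of these components is polar, and the functions are holomorphic on the polydisc. Since $q\mapsto e^t$ is invertible at $0$, A(1) follows. ∎

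## 6. The theory of one branch point

Let $F^{\rm pt}_g(x)$ be the Witten–Kontsevich potential in the dilaton-shifted times $x(z)=\sum x_kz^k$. If $x=-z\exp(-\sum\hat t_kz^k)$ and $g\ge 2$, it equals $\int_{\overline{\mathcal M}_g}\exp\sum\hat t_k\kappa_k$. This is the vertex in [E], where $x/z$ is a normalized Laplace transform of the one-form on the spectral curve. Put
$$\mathsf E(z)=\sum_{k\ge0}(2k-1)!!\,z^k\varepsilon^{-2k-1}.$$

The next lemma is a form of the universal gap theorem of [CGYZ]. We give a different proof.

**Lemma 6.** Let $a,b\in\mathbb C[[\varepsilon,z]]$. Suppose that $t=b|_{z=0}$ has a simple zero at $\varepsilon=0$, and that $x=a+b\mathsf E$ has $x_0=0$. Then for $g\ge2$,
$$F^{\rm pt}_g(x)+\frac{B_{2g}}{2g(2g-2)}t^{2-2g}\in\mathbb C[[\varepsilon]].$$

*Proof.* Only finitely many $x_k$ matter, so we may take $a,b$ polynomial in $z$. Put $\hat x(w)=\sum x_kw^k/k!$ and $s=\sqrt{\varepsilon^2-2w}$. Then $\hat{\mathsf E}=1/s$, and multiplication by $z$ becomes integration from $w=0$. Hence $\hat x=f(s)/s$ for a polynomial $f=t+f_1s+f_2s^2+\cdots$ over $\mathbb C[[\varepsilon]]$. Since $f(\varepsilon)=0$, the coefficient $f_1$ is a unit.

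Now treat $t,f_1,f_2,\dots$ as variables. Let $s_0=-t/f_1+O(t^2)$ be the small root of $f$, and let $u=(\varepsilon^2-s_0^2)/2$ be the corresponding root of $\hat x$. The string equation gives [IZ]
$$\partial_{x_i}\partial_{x_j}F_0^{\rm pt}=\int_0^u\frac{w^{i+j}}{i!\,j!}\,dw,\qquad F_1^{\rm pt}=-\tfrac1{24}\log(-\hat x'(u)),$$
and $F^{\rm pt}_g(x)=F_g^{\rm pt}(0,\hat x'(u),\hat x''(u),\dots)$ for $g\geq 2$. Therefore
$$\partial_t^2F_0^{\rm pt}=\log\frac{\varepsilon}{s_0},\qquad\partial_t\partial_{f_1}F_0^{\rm pt}=\varepsilon-s_0,\qquad F_1^{\rm pt}=\tfrac1{12}\log s_0-\tfrac1{24}\log f'(s_0).$$
For $g\ge2$, the function $F_g^{\rm pt}$ lies in $\mathbb C[f_1^{\pm1},f_2,\dots]((t))$ and is homogeneous of degree $2-2g$ in $f$.

Let $F=\sum\hbar^{2g-2}F^{\rm pt}_g$, and let $F_\pm$ be its value at $x\pm\hbar\mathsf E$, that is, at $t\pm\hbar$. The function $e^F$ is a KdV tau function [K]. The Wronskian of its two wave functions is constant (see [BDY]), which reads
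$$e^{F_++F_--2F}\Big(\varepsilon-\tfrac\hbar2\,\partial_{f_1}(F_+-F_-)\Big)=\varepsilon .$$
At each order in $\hbar$ and $x_0$ this is a polynomial identity in $\varepsilon^{\pm1},x_1^{\pm1},x_2,\dots$. So it applies to our times.

The asymptotic series of the Barnes function,
$$\mathsf G=\hbar^{-2}\big(\tfrac12t^2\log t-\tfrac34t^2\big)-\tfrac1{12}\log t+\sum_{g\ge2}\frac{B_{2g}}{2g(2g-2)}(\hbar/t)^{2g-2},$$
satisfies $\mathsf G_++\mathsf G_--2\mathsf G=\log t$. So $\Psi=F+\mathsf G$ satisfies the Wronskian identity with right side $\varepsilon t$. The functions $\partial_t^2\Psi_0$, $\partial_t\partial_{f_1}\Psi_0$ and $\Psi_1$ are regular at $t=0$.

Suppose that $\Psi_2,\dots,\Psi_{g-1}$ are regular. The coefficient of $\hbar^{2g}$ shows that $s_0\partial_t^2\Psi_g-\partial_t\partial_{f_1}\Psi_g$ is regular. Suppose that $\Psi_g$ has lowest order $j<0$ in $t$. Its part of that order is then killed by $t\partial_t^2+f_1\partial_{f_1}\partial_t$.

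On a monomial $t^jf_1^k\prod_{i\ge2}f_i^{\nu_i}$, this operator acts by $j(j+k-1)/t$. Homogeneity gives $j+k-1=1-2g-\sum\nu_i<0$, a contradiction. So $\Psi_g$ is regular. ∎

## 7. The spectrum

From now on $Y=\prod\mathbb P^{n_a}$, so $J_d=\prod_a\prod_{m=1}^{d_a}(p_a+mz)^{-n_a-1}$.

Comparing the terms of (4) under $k_i\mapsto k_i+1$, and under $d_a\mapsto d_a+1$ at fixed $k$, gives differential equations for $I_M$. Their symbols at $z=0$ are relations in the quantum ring. So every joint eigenvalue $(p,\xi)$ of the operators $A_{p_a},A_{\xi_i}$ satisfies
$$\xi_i(E_i-\lambda_i)^2=b_iE_i^2,\qquad p_a^{n_a+1}\prod_i(1-E_i/\lambda_i)^{\ell_{ia}}=q_a\prod_iE_i^{\ell_{ia}},\tag{10}$$
where $E_i=2\xi_i+L_i(p)$. As in Lemma 4, the block of $Z$ is exactly the generalized eigenspace of the eigenvalue $0$.

Near $(p,\xi)=0$, the first equations determine $\xi$ as a function of $p$. The second equations become
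$$p_a^{n_a+1}=q_a\prod_i\big(L_i+c_iL_i^2+O(L_i^3)\big)^{\ell_{ia}},\qquad c_i=2b_i/\lambda_i^2+1/\lambda_i.\tag{11}$$

**Proof of Theorem A(3).** Suppose that (2) has only the zero solution at $q$. Then for nearby parameters, $0$ is the only solution of (11) in a fixed neighbourhood. So the block of $Z$ stays separated from the rest of the spectrum. By (7), with a general $\zeta$, all $\Pi^{(k)}$ are holomorphic there. Away from the poles of the gauge operators, (9) is holomorphic too. Lemma 3 finishes the proof. ∎

Call a solution of (10) over $\overline K$ *principal* if all $E_i\neq0$.

**Lemma 7.** Every principal solution is a simple eigenvalue. There is a vector $\mathsf r\in H\otimes\overline K[[z]]$ with $(\mathsf r,\mathsf r)=1$ and
$$z\nabla \mathsf r=-du\cdot \mathsf r,\qquad du=\sum p_a\,d\log q_a+\sum\xi_i\,d\log b_i .$$
The vertex theory splits into the block of $Z$, the line of $\mathsf r$, and a third summand. On the line of $\mathsf r$ it is the Witten–Kontsevich theory at $x=-z(\mathsf r,1)$. The coefficients of $\mathsf r\otimes \mathsf r$ lie in the field generated over $K$ by the eigenvalue.

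*Proof.* The variety of principal solutions $(p,\xi,q,\gamma)$ is obtained from an open set of $(p,\xi)$-space by adjoining the $\sqrt{\xi_i}$. It is irreducible, so the principal solutions form one Galois orbit over $K$. The eigenvalues on the block $F_\emptyset$ reduce to $E_i=\lambda_i$, so they are principal. Hence all principal solutions are eigenvalues, with equal multiplicities.

Put $\omega_i=\gamma_iE_i/(E_i-\lambda_i)$. Then (10) reads
$$\xi_i=\omega_i^2,\qquad\omega_i(E_i-\lambda_i)=\gamma_iE_i,\qquad p_a^{n_a+1}=Q_a\prod_i\omega_i^{\ell_{ia}}.$$
By the implicit function theorem, there are $2^r\prod(n_a+1)$ distinct solutions reducing to $p=0$, $\omega_i=\pm\sqrt{\lambda_i/2}$. They all belong to the block $F_\emptyset$, which has exactly this rank. So the multiplicity is one, and $\Omega^{F_\emptyset}_\sigma$ is semisimple.

By Teleman's theorem [Te], a semisimple CohFT with unit is obtained from its topological part by a unique $R$-matrix. In the family of shifts, the columns of this matrix, multiplied by the exponentials $e^{u/z}$, solve the quantum differential equation. Compose this with Proposition 2, over the algebraic closure of the Novikov field. The linear part of the translation only rescales the rank-one theories, by the dilaton equation. We obtain $\mathsf r$ and the splitting for the eigenvalues of $F_\emptyset$.

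An automorphism fixing $K$ and the eigenvalue fixes the projector onto the line of $\mathsf r$, by (7). By Teleman's uniqueness in rank one, it fixes $\mathsf r$ up to sign. This proves the algebraicity claims.

Galois conjugation now gives the result for all principal solutions. It preserves the block of $Z$, because $\Pi$ and the correlators for (9) are defined over $K$. ∎

## 8. Proof of Theorem B

Write $X^I$ for $X^I_\delta$. The function in the theorem is meromorphic. So it suffices to prove regularity on a curve transverse to $\mathcal D$ at a very general point, with $\gamma$ fixed and very general.

### Step 1. Exactly one eigenvalue collides with the block of $Z$

Let $p^0$ be a solution of (2) at our point, with all $p_a^0$ and $L_i(p^0)$ nonzero. Along the parametrization (2),
$$\sum p_a\,d\log q_a=\sum(n_a+1)\,dp_a-\sum dL_i=0 .$$
So $\sum p_a^0\,d\log q_a$ is conormal to $\mathcal D$.

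For any eigenvalue, the form $du$ is closed. This follows by taking traces in $\partial_\zeta A_{\zeta'}=\partial_{\zeta'}A_\zeta$ over its generalized eigenspace.

Suppose that a nonzero eigenvalue tends to $0$ at our point, and hence along $\mathcal D$. The primitive $u$ vanishing on $\mathcal D$ is a Puiseux series in an equation of $\mathcal D$. So the direction of $du$ tends to the conormal. Thus $p=\rho\tilde p$, with $\rho\to0$, $\tilde p\to p^0$ and $\tilde p_1=p^0_1$.

Divide (11) by $\rho^{n_a+1}$. This expresses $q$ as a holomorphic function of $(\rho,\tilde p)$, which at $\rho=0$ parametrizes $\mathcal D$. Its $\rho$-derivative pairs with the conormal to give $-\sum c_iL_i(p^0)^2$, which is nonzero for general $b$. So $(\rho,\tilde p)$ are local coordinates.

Hence there is exactly one colliding solution. It is principal, so it is a simple eigenvalue by Lemma 7. It is holomorphic and vanishes to first order on $\mathcal D$. Choose the coordinate $\varepsilon$ on our curve so that $u=-\varepsilon^2/2$.

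Let $\Pi_1$ be the projector onto the sum of $\mathcal M_Z$ and the line of $\mathsf r$. This part of the spectrum is separated from the rest, so $\Pi_1$ is holomorphic by (7).

Put $y_0=(\mathsf r,1)|_{z=0}$, and let $\nabla=\partial_\varepsilon-A/z$ be the connection along the curve. The function $\eta(A^3\Pi_1^{(0)}1,1)$ is holomorphic. By (6) it equals $\langle\partial_\varepsilon^2\varpi,\partial_\varepsilon\varpi\rangle-\varepsilon^3y_0^2$. The conifold condition makes the first term $(\partial_\varepsilon X^1)^3/X^1+O(1)$. Therefore
$$y_0^2=(X^1)^2\varepsilon^{-6}+O(\varepsilon^{-3}).\tag{12}$$
In particular, $y_0$ is meromorphic with a double pole. By the last assertion of Lemma 7, $\mathsf r$ is meromorphic.

Put $\mathcal O=\mathbb C[[\varepsilon]]$ and $\Bbbk=\mathbb C((\varepsilon))$. Let $\mathcal M$ be the even part of $\Pi_1(H\otimes\mathcal O[[z]])$. It is free of rank $2h+3$, and
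$$\mathcal M\otimes\Bbbk[[z]]=\mathcal M_Z^{\rm ev}\oplus\Bbbk[[z]]\,\mathsf r,\qquad z\nabla \mathsf r=\varepsilon \mathsf r .$$
Call the elements of $\mathcal M[z^{-1}]$ *regular*.

With $\mathsf N=\delta^1\langle\delta^1,\cdot\rangle$, the conifold condition gives $\mathcal V_\Bbbk=\varepsilon^{\mathsf N}(H^{\rm ev}(Z)\otimes\Bbbk)$. The flat vectors in $\mathcal V_\Bbbk$ are the constant vectors in $(\delta^1)^\perp$.

### Step 2. The singular part of $\mathsf r$

**Lemma 8.** Every vector of $(\delta^1)^\perp$ is regular. There is $c(z)\in\mathbb C((z))$ such that $\mathsf r-c(z)\mathsf E(-z)\delta^1$ is regular.

*Proof.* Put $D=z\nabla$, $D'=\varepsilon-z\nabla$ and $\Theta=D'\nabla$. Then
$$[\Theta,D']=D',\qquad[\Theta,D]=-D,\qquad D'D=z\Theta,\qquad DD'=z(\Theta+1).$$
These operators preserve $\mathcal V_\Bbbk[[z]]\oplus\Bbbk[[z]]\mathsf r$. They therefore preserve the submodule $\mathcal L$ of its regular elements. By (8), $\mathcal M\subset\mathcal L\subset z^{-3}\mathcal M$. So $\mathcal L/z$ is a full $\mathcal O$-lattice in $\mathcal V_\Bbbk\oplus\Bbbk \mathsf r$.

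Modulo $z$, the operator $\Theta$ acts as $\varepsilon\partial_\varepsilon+\mathsf N$ on $\mathcal V_\Bbbk$, and it sends $\varepsilon^j\mathsf r$ to $-(j+1)\varepsilon^j\mathsf r$. Hence, for each integer $j$, the space $\mathcal L/z$ is the direct sum of a finite-dimensional generalized $j$-eigenspace and a subspace on which $\Theta-j$ is bijective. The eigenspace has dimension $2h+2$ for $j\gg0$. It is spanned by $\varepsilon^{-j-1}\mathsf r$ for $j\ll0$.

Such decompositions are canonical and pass to extensions, so they exist on every $\mathcal L/z^k$. The inverse limit of the generalized $j$-eigenspaces is a free $\mathbb C[[z]]$-module $\mathcal L_j$, whose rank is the dimension of the eigenspace modulo $z$.

Unless $j=-1$, the maps $D':\mathcal L_j\to\mathcal L_{j+1}$ and $D:\mathcal L_{j+1}\to\mathcal L_j$ are injective, because both composites are. Thus $\mathcal L_0$ has rank $2h+2$ and $\mathcal L_{-1}$ has rank one.

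The kernel of $D$ on $\mathcal L_0$ has rank at least $2h+1$. No nonzero multiple of $\mathsf r$ is flat. So this kernel spans $(\delta^1)^\perp((z))$, which proves the first claim.

Let $m$ generate $\mathcal L_{-1}$. Then $(\Theta+1)m=\mu m$ with $\mu\in z\mathbb C[[z]]$. The $\mathsf r$-component $\sum g_j\varepsilon^j$ of $m$ is nonzero, because that of $D^km$ is nonzero for large $k$. It satisfies
$$(j+\mu)g_j=-z(j+1)(j+2)g_{j+2}.$$
For $j>0$, iteration makes $g_j$ divisible by every power of $z$, so $g_j=0$. The cases $j=-1,-2$ and descending induction give $g_j=0$ for $j<0$. Hence $g_0\ne0$ and $\mu=0$.

It follows that $v=D'm$ is flat. The operator $D'$ is invertible on $\mathcal V_\Bbbk((z))$, and $(\varepsilon-z\partial_\varepsilon)\mathsf E(-z)=1$. Therefore $m=g_0\mathsf r+\mathsf E(-z)v$.

For $\delta\in(\delta^1)^\perp$, the pairing $(\delta,m)$ has no pole in $\varepsilon$. This forces $\langle\delta,v\rangle=0$. So $v$ is a multiple of $\delta^1$. ∎

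By Lemma 8 and (6), the times $x=-z(\mathsf r,1)$ have the form $a+b\mathsf E$. Here $a\in\mathcal O[[z]][z^{-1}]$, and $b$ is a $\mathbb C((z))$-multiple of $U(-z)X^1$.

Since $x_1=-y_0$ has a pole, $b\ne0$. Write $b=z^j(c_0X^1+O(z))$ with $c_0\in\mathbb C^*$. If $j\ge1$, then $x_1$ has no pole. If $j\le0$, it has a pole of order exactly $2-2j$. So (12) forces $j=0$, and then $a\in\mathcal O[[z]]$.

Now $x_1=c_0X^1\varepsilon^{-3}+O(\varepsilon^{-1})$, and (12) gives $c_0^2=1$. Lemma 6 yields
$$F_g^{\rm pt}(x)+\frac{B_{2g}}{2g(2g-2)}(X^1)^{2-2g}\in\mathcal O.\tag{13}$$

### Step 3. The poles cancel

Put
$$v_0=z^3\delta^0,\qquad v_a=z^2\big(\delta^a-(X^a/X^0)\delta^0\big).$$
By (6), their pairings with all $(z\nabla_p)^\nu\Pi1$ are power series in $z$. So they lie in $\mathcal M_Z^{\rm ev}$. They are regular by Lemma 8, so they lie in $\mathcal M$.

Pair them with the vectors $\Pi_11$ and $z\nabla_{p_a}\Pi_11$ of $\mathcal M$. The resulting matrix is invertible modulo $(\varepsilon,z)$, because $X^0\neq0$ and the $X^a/X^0$ are coordinates. Hence the $v_I$ span an isotropic direct summand $\Lambda\subset\mathcal M$ of rank $h+1$. Let $\Lambda_\Bbbk$ be its $\Bbbk[[z]]$-span, and note that $\Lambda_\Bbbk\subset G^2$.

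Modulo $\Lambda_\Bbbk$, the vector $\mathsf r$ is a power series in $z$, and by Lemma 8 it has no pole in $\varepsilon$. So there is $\tilde{\mathsf r}\in\mathcal M$ with $\tilde{\mathsf r}-\mathsf r\in\Lambda_\Bbbk$. It has norm one and is orthogonal to $\Lambda$.

Complete the $v_I$ by isotropic dual vectors in two ways. Choose $\tilde v^I\in\mathcal M$ orthogonal to $\tilde{\mathsf r}$, and choose $v^I\in\mathcal M_Z^{\rm ev}$. Put
$$\tilde C=\tilde{\mathsf r}\otimes\tilde{\mathsf r}+\sum(v_I\otimes\tilde v^I+\tilde v^I\otimes v_I),\qquad C=\sum(v_I\otimes v^I+v^I\otimes v_I).$$
Add to both the odd part of $(\Pi_1\otimes\Pi_1)\eta^{-1}$, which is regular and equals that of $(\Pi\otimes\Pi)\eta^{-1}$.

The equations $(v^a,v_0)=0$ give $v^a\in G^1$. Thus $C$ lifts a frame whose Lagrangian is spanned by the $\delta^I$. By $(\ast\ast)$, Lemma 5 and the dilaton equation, the genus $g$ $C$-correlator of $z\Pi1$ is $(2g-2)\mathcal F_g^\delta$.

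The tensor $\tilde C$ is admissible for $\Pi_1$ and has coefficients in $\mathcal O$. By Lemma 3, the genus $g$ $\tilde C$-correlator of $z\Pi_11$ lies in $\mathcal O$. Compute it as a graph sum of the $(C+\mathsf r\otimes \mathsf r)$-correlators, with edge
$$(C+\mathsf r\otimes \mathsf r-\tilde C)/(z+w).$$

The difference $\tilde v^I-v^I$ is orthogonal to $\Lambda$, so it lies in $\Lambda_\Bbbk\oplus\Bbbk[[z]]\mathsf r$. Hence every term of the edge has both factors in $\Lambda_\Bbbk\oplus\Bbbk[[z]]\mathsf r$, and at least one factor in $\Lambda_\Bbbk$.

A graph with an edge therefore has a $Z$-vertex with all insertions in $G^1$ and at least one in $G^2$. This vertex vanishes by $(\ast\ast)$. Only the two one-vertex graphs remain, and the dilaton equation gives
$$(2g-2)\big(\mathcal F_g^\delta+F_g^{\rm pt}(x)\big)\in\mathcal O .$$
Together with (13), this proves Theorem B. ∎
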